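\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheoremstyle{numit}{}{}{\itshape}{}{\bfseries}{.}{ }{(#2) #1}
\newtheoremstyle{numrm}{}{}{}{}{\bfseries}{.}{ }{(#2) #1}
\theoremstyle{numit}
\newtheorem{The}{Theorem}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{numrm}
\newtheorem{Def}[The]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\pto}{\rightsquigarrow}
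\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Int}{int}

\begin{document}

\begin{center}
{\Large Representation of the causal logic by the local algebras of an interacting field: Haag's lattice postulate in the $P(\varphi)_2$ models}

\vspace{0.4cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Haag proposed that the local von Neumann algebras of a quantum field theory should represent the lattice of causally complete regions, including the joins of timelike separated regions. For the free field this is false. We prove the join law in every interacting $P(\varphi)_2$ model, at every coupling and in every locally normal representation: the algebra of any bounded open set equals the algebra of its causal completion. In particular, arbitrarily small neighbourhoods of two timelike separated events generate the algebra of the whole double cone between them. Among the $P(\varphi)_2$ models this property is equivalent to the presence of interaction.

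In an irreducible representation the net also respects complements of finite unions of strictly spacelike separated double cones, and meets of such regions in general position. General position cannot be dropped, because lightlike segments are shown to carry observables.
\end{abstract}

\section{Introduction}

\hspace*{6mm}\textbf{Representations of the causal logic.} The causally complete subsets of Minkowski spacetime form an orthomodular lattice, the causal logic of Ceg{\l}a and Jadczyk \cite{CJ77}, see also \cite{C02}. Building on \cite{C24}, Castrigiano, De Rosa and Moretti represented it covariantly by effects, first for the massive scalar boson \cite{CDM25} and then for the electron \cite{CDM26}. Lechner and de Oliveira \cite{LO26} use real projections instead. These representations are required to respect only the joins of mutually separated regions. Moreover, the effects of separated regions need not commute, and for this reason \cite{CDM25} ends by pointing to the local algebras of quantum field theory.

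\textbf{Haag's postulate.} For local algebras there is an older and much stronger demand. Haag \cite[sec.\,III.4]{H96} proposed, tentatively, that the vacuum sector of a theory is a homomorphism $M\mapsto\cA(M)$ from the lattice of causally complete regions into the lattice of von Neumann algebras:
\begin{align}
\cA(M\vee N)&=\cA(M)\vee\cA(N), \tag{J}\\
\cA(M^\perp)&=\cA(M)', \tag{C}\\
\cA(M\cap N)&=\cA(M)\cap\cA(N). \tag{M}
\end{align}
Some restriction on the regions is understood, since otherwise single points would have to carry observables \cite[sec.\,III]{C02}. The law (C) is Haag duality. The radical law is (J). If $M$ and $N$ are tiny neighbourhoods of two timelike separated events, then $M\vee N$ contains the double cone spanned by these events, however large it is.

\textbf{Earlier results.} The timelike tube theorem of Borchers \cite{B61} and Araki \cite{A63a}, extended to analytic spacetimes by Strohmaier and Witten \cite{SW23}, does produce the algebra of this double cone. But it needs a neighbourhood of an entire timelike curve joining the two events. Without the curve the conclusion is false for the free field, by an example of Araki \cite{A64}, see \cite[sec.\,5.4]{GP21}. So (J) is usually replaced by weaker forms of additivity, as in \cite{HSSS25}. To our knowledge no relativistic quantum field theory was known to satisfy (J) for small timelike separated regions.

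\textbf{Heuristic.} Let the field equation contain a power $\varphi^d$ with $d\ge3$. From a small interval send out a train $f$ of high and narrow pulses. One can arrange that $f,\dots,f^{d-1}$ are small on average while $f^d$ is not. The rest of the field then feels the train as an external source placed along a light ray. This source can emit further pulse trains, which act as sources in their turn. By iteration every source in the future of the interval is imitated. The same can be done backwards in time from a second interval. Between the two intervals one thus controls the field from both sides, and commutators of the two controls yield the field itself.

The iteration is modelled on the saturation method of geometric control theory, as used by Agrachev and Sarychev \cite{AS05}. Nonlinear wave interactions serve as artificial sources in the work on classical inverse problems by Kurylev, Lassas and Uhlmann \cite{KLU18}. Separated emitters and receivers are treated there by Feizmohammadi, Lassas and Oksanen \cite{FLO21}.

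\textbf{Sources and their imitation.} The pulse trains have unbounded amplitudes and frequencies. In sec.\,\ref{SRC} we prove a comparison result (\ref{COMP}) for the quantum evolution which is insensitive to both. In sec.\,\ref{IMI} it is used to carry out the iteration. The outcome (\ref{IMIT}) is that a Weyl operator anywhere in the future of an interval can be imitated by Weyl operators in that interval.

\textbf{The join law.} The main result is (\ref{MAIN}). In every $P(\varphi)_2$ model with $\deg P\ge4$,
$$\cA(G^{\perp\perp})=\cA(G)$$
holds for every bounded open set $G$, and for a class of unbounded ones which includes the wedges. No connectedness or regularity of $G$ and no smallness of the coupling is assumed. This gives (J), see (\ref{JOIN}), and it assigns to each local observable a smallest region of localization in the causal logic (\ref{LOC}). For $\deg P\le2$ the equality fails (\ref{FREE}). Hence it is a local criterion for interaction.

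\textbf{Complements, meets, lightlike segments.} In an irreducible representation all three laws hold for finite unions of strictly spacelike separated double cones and their complements, with (M) restricted to regions in general position (\ref{HAAG}). This restriction is needed. Every lightlike segment carries observables (\ref{NULL}), so that (M) fails for two double cones with a common edge.

\section{Notations and notions}\label{NN}

\textbf{Causal logic.} Points of the Minkowski plane $\R^2$ are written $z=(t,x)$, and $\Box=\partial_t^2-\partial_x^2$. The chronological future and past $I^\pm(M)$ of a set $M$ are open. Two distinct points are \textbf{achronally separated}, $z\perp z'$, if $|t-t'|\le|x-x'|$. Put $M^\perp:=\{z:z\perp z'\text{ for all }z'\in M\}$. The \textbf{causal logic} $\mathcal{C}$ consists of the sets $M=M^{\perp\perp}$. Its meet is the intersection and its join is $M\vee N=(M\cup N)^{\perp\perp}$.

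For open $G$ one has $G^\perp=\R^2\setminus(I^+(G)\cup I^-(G))$. An open set is achronally separated from a set if and only if it is spacelike separated from it. So the interior of $G^{\perp\perp}$ is the same if, as in \cite{H96}, one works with spacelike complements.

We call an open set $G$ \textbf{tame} if $G^\perp=(G\cap\{|t|<T\})^\perp$ for some $T<\infty$. Bounded open sets are tame, and so are finite unions of tame sets.

A \textbf{double cone} is a nonempty set $I^+(z)\cap I^-(z')$. Intervals $B,J\subset\R$ are nonempty, open and bounded. The double cone \textbf{over} $\{s\}\times B$ is $\{(t,x):[x-|t-s|,x+|t-s|]\subset B\}$.

\medskip\noindent
\textbf{Time zero fields.} All test functions are real. Let $m>0$ and $\mu:=(m^2-\partial_x^2)^{1/2}$. Let $\cF$ be the Fock space of the free scalar field of mass $m$, with vacuum $\Omega$, Hamiltonian $H_0$ and canonical time zero fields $\varphi,\pi$. Put $\cD:=\bigcap_n\dom(H_0^n)$. For $a,b\in C_c^\infty(\R)$ the Weyl operator
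$$W(a,b):=\exp i\big(\varphi(b)-\pi(a)\big)$$
leaves $\cD$ invariant, and $W(a,b)^*\,\cdot\,W(a,b)$ shifts $\varphi$ by $a$ and $\pi$ by $b$. For open $E\subset\R$ let $\cW(E)$ be the group of all $\theta W(a,b)$ with $|\theta|=1$ and $a,b\in C_c^\infty(E)$. Put $\cR(E):=\cW(E)''$ and $\cW:=\cW(\R)$. The $C^*$-algebra generated by the $\cR(B)$, with $B$ an interval, is denoted by $\mathfrak{A}$.

We write $X_n\pto X$ if $\theta_nX_n\to X$ strongly for suitable phases $\theta_n$. For unitaries this convergence is compatible with products and adjoints.

The integral kernel $C(x-y)$ of $(2\mu)^{-1}$ has a logarithmic singularity and decays exponentially, so $C\in L^s$ for $1\le s<\infty$. For integers $r\ge1$ put
$$|h|_r^2:=\iint h(x)\,C(x-y)^r\,h(y)\,dx\,dy .$$
These norms are translation invariant, and by Young's inequality
\begin{equation}\label{YOUNG}
|h|_r\le c_{r,p}\|h\|_{L^p}\qquad(1<p\le2).
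\end{equation}

\medskip\noindent
\textbf{The $P(\varphi)_2$ model.} Let $P$ be a real polynomial bounded from below. The model is \textbf{interacting} if $\deg P\ge4$. In this case $d:=\deg P-1\ge3$ is odd, and $\kappa>0$ denotes the leading coefficient of $P'$. Let $0\le g\in C_c^\infty(\R)$ equal $1$ on $[-\ell,\ell]$. We use the following classical facts, see \cite{GJ85} and for (K2) also \cite[sec.\,X.9]{RS}.

\begin{itemize}
\item[(K1)] For $h\in L^2$ with compact support and $\psi\in\cD$ the Wick powers satisfy
$\|\wick{\varphi^r}(h)\psi\|\le c_r|h|_r\,\|(H_0+1)^{r/2}\psi\|$.
\item[(K2)] $H_0+\wick{P(\varphi)}(g)$ is essentially selfadjoint on $\cD$ and bounded from below. Its closure is denoted by $H$.
\item[(K3)] There is a group of automorphisms $\alpha_t$ of $\mathfrak{A}$, independent of $g$, with the following properties, where $B_t:=B+[-|t|,|t|]$. One has $\alpha_t(\cR(B))\subset\cR(B_t)$, and $\alpha_t(X)=e^{itH}Xe^{-itH}$ for $X\in\cR(B)$ if $B_t\subset(-\ell,\ell)$.
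\end{itemize}
In every argument $\ell$ is taken so large that the last formula applies to the operators at hand.

\medskip\noindent
\textbf{Local algebras.} We call $\alpha_t(W(a,b))$ a \textbf{Weyl operator at time $t$}. It is \textbf{localized} in $M\subset\R^2$ if $\{t\}\times(\supp a\cup\supp b)$ lies in the interior of $M$.

Fix a representation $\rho$ of $\mathfrak{A}$ on a Hilbert space $\mathcal{H}$ which is \textbf{locally normal}, i.e., normal on each $\cR(B)$. The physical vacuum representations are of this kind \cite{GJ70,GJ85}. At weak coupling the vacuum representation is irreducible and Poincar\'e covariant with positive energy \cite{GJS74}. Define
$$\cA(M):=\{\rho(u):u\text{ is a Weyl operator localized in }M\}''.$$
For the Fock representation we write $\cA_\cF(M)$. For bounded $M$ one has $\cA(M)=\rho(\cA_\cF(M))$. A partition of unity and the Weyl relations show
\begin{equation}\label{ADD}
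\cA\Big(\bigcup_iG_i\Big)=\bigvee_i\cA(G_i)\qquad\text{for any family of open sets }G_i.
\end{equation}
By (K3) the algebras of spacelike separated sets commute, and
\begin{equation}\label{DIAM}
\cA_\cF(O)=\alpha_s(\cR(B))\qquad\text{for the double cone $O$ over }\{s\}\times B.
\end{equation}

Two further known facts enter only after the main result is proved.
\begin{itemize}
\item[(K4)] The proper orthochronous Poincar\'e group acts on $\mathfrak{A}$ by automorphisms $\beta_\Lambda$, and $\beta_\Lambda(\cA_\cF(O))=\cA_\cF(\Lambda O)$ for all double cones $O$. See \cite{CJ70,R72}.
\item[(K5)] If $\overline B\subset J$, then there is a type I factor between $\cR(B)$ and $\cR(J)$, and $\cR(B)'\cap\cR(J)=\cR(J\setminus\overline B)$. These are the split property and the relative duality of the free massive field. See \cite{A63b,A64,B74,D79}, and for two dimensions also \cite{M98}.
\end{itemize}
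A normal representation of a factor is faithful. So $\rho$ is faithful on each $\cR(B)$ by (K5).

\section{Comparison of evolutions with external sources}\label{SRC}

The aim of this section is (\ref{COMP}) Proposition, the analytic input of the paper. Fix $T>0$. Let $\cS$ be the space of smooth functions on $[0,T]\times\R$ with compact support in $[0,T]\times(-\ell,\ell)$. For $k\in\cS$ write $k(t):=k(t,\cdot)$ and
$$L_k:=i\partial_t-H-\varphi(k(t)).$$

\begin{Lem}\label{PROP}
Let $k\in\cS$. There are unitaries $U_k(t)$, $0\le t\le T$, with $U_k(0)=1$, such that for $\psi\in\dom H$ the path $\psi(t):=U_k(t)\psi$ is $C^1$ in $\cF$, is continuous in the graph norm of $H$, and solves $L_k\psi(\cdot)=0$. Moreover:
\begin{itemize}
\item[\emph{(a)}] Let $\eta$ be a continuous, piecewise $C^1$ path in $\cF$ with values in $\dom H$, and let $L_k\eta$ be piecewise continuous. Then $\|\eta(s)-U_k(s)\eta(0)\|\le\int_0^s\|L_k\eta\|\,dt$.
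\item[\emph{(b)}] For $\psi\in\dom H$ and $\varepsilon>0$ there is a polygonal path $\eta$ with vertices in $\cD$ such that $\sup_t\|\eta(t)-\psi(t)\|\le\varepsilon$ and $\int_0^T\|L_k\eta\|\,dt\le\varepsilon$.
\end{itemize}
\end{Lem}

\begin{proof}
Applying (K2) to $2P$ gives $H_0\le2H+c$ on $\cD$. Together with (K1) this yields
$$\|\varphi(h)\psi\|\le c'\,|h|_1\,\|(H+c')^{1/2}\psi\|,$$
first on $\cD$ and then on $\dom H$. So $H+\varphi(k(t))$ is selfadjoint on the fixed domain $\dom H$, and it is $C^1$ in $t$ as a map from $\dom H$ to $\cF$. Under these conditions Kato's theorem on evolution equations \cite[ch.\,5, Theorem 4.8]{P83}, applied in both time directions, provides $U_k$.

(a) For $\psi\in\dom H$ the derivative of $\langle\psi(t),\eta(t)\rangle$ is $-i\langle\psi(t),L_k\eta(t)\rangle$. Integrate, and take the supremum over $\|\psi\|\le1$.

(b) The polygonal interpolations of $\psi(\cdot)$ on finer and finer meshes converge uniformly in the graph norm, and their derivatives converge uniformly in $\cF$. Fix a fine mesh. Then approximate the finitely many vertices in the graph norm by vectors of the core $\cD$.
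\end{proof}

Put $P_r(y):=\big(P^{(r)}(y)-P^{(r)}(0)\big)/r!$. For $a,b\in C_c^\infty(-\ell,\ell)$ the binomial formula for Wick powers gives, on $\cD$,
\begin{equation}\label{SHIFT}
W(a,b)^*HW(a,b)=H+\varphi(\mu^2a)+\pi(b)+\sum_{r\ge1}\wick{\varphi^r}(P_r(a))+\text{const}
\end{equation}
with a real constant. For $f\in\cS$ put $W_f(t):=W(f(t),\partial_tf(t))$.

\begin{Pro}\label{COMP}
Let $0<s\le T$ and $k,k_n,f_n\in\cS$. Suppose that
$$\delta_n:=\int_0^s\Big(\big|k_n-k+(\Box+m^2)f_n+P_1(f_n)\big|_1+\sum_{r\ge2}\big|P_r(f_n)\big|_r\Big)\,dt\;\longrightarrow\;0,$$
the norms being taken at fixed time. Then $W_{f_n}(s)^*\,U_{k_n}(s)\,W_{f_n}(0)\pto U_k(s)$.
\end{Pro}

\begin{proof}
On $\cD$ the map $t\mapsto W_f(t)$ is strongly $C^1$. By the Weyl relations, $W_f^*\,i(\partial_tW_f)$ equals $\pi(\partial_tf)-\varphi(\partial_t^2f)$ plus a real continuous function of $t$. Combine this with (\ref{SHIFT}). For every polygonal path $\eta$ in $\cD$ one obtains
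$$W_{f_n}^*L_{k_n}W_{f_n}\eta=L_k\eta-R_n\eta+c_n\eta.$$
Here $c_n$ is a real continuous function of $t$, independent of $\eta$, and
$$R_n:=\varphi\big(k_n-k+(\Box+m^2)f_n+P_1(f_n)\big)+\sum_{r\ge2}\wick{\varphi^r}(P_r(f_n)).$$
Put $\theta_n(t):=\exp i\int_0^tc_n$. Then $L_{k_n}(\theta_nW_{f_n}\eta)=\theta_nW_{f_n}(L_k\eta-R_n\eta)$.

Let $\psi\in\dom H$ and $\varepsilon>0$, and choose $\eta$ as in (\ref{PROP})(b). This path lies in a finite dimensional subspace of $\cD$ and does not depend on $n$. So (K1) gives $\int_0^s\|R_n\eta\|\,dt\le C_\eta\delta_n$. Now (\ref{PROP})(a), applied to $k_n$ and the path $\theta_nW_{f_n}\eta$, yields
$$\big\|\theta_n(s)U_k(s)\psi-W_{f_n}(s)^*U_{k_n}(s)W_{f_n}(0)\psi\big\|\le3\varepsilon+C_\eta\delta_n .$$
Let $n\to\infty$ and then $\varepsilon\to0$. Since $\dom H$ is dense, the claim follows.
\end{proof}

\begin{Cor}\label{CRIT}
Let the model be interacting and put $q:=d-\frac12$. Then $\delta_n\to0$ holds if
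$$\sup_t\|f_n(t)\|_{L^q}\to0\qquad\text{and}\qquad\sup_t\big|k_n-k+\Box f_n+\kappa f_n^d\big|_1\to0 .$$
\end{Cor}

\begin{proof}
The polynomials $m^2y+P_1(y)-\kappa y^d$ and $P_r(y)$, $r\ge2$, are linear combinations of the powers $y^e$ with $1\le e\le d-1$. Put $p:=q/(d-1)\in(1,2]$. The supports lie in $(-\ell,\ell)$, so H\"older's inequality gives $\|f_n^e\|_{L^p}\le c\|f_n\|_{L^q}^e$. Now use (\ref{YOUNG}).
\end{proof}

\section{Imitation of a Weyl operator from a distant interval}\label{IMI}

The result of this section is (\ref{IMIT}) Theorem. The model is interacting and $q=d-\frac12$. Fix an interval $B$ and $T>0$, and let $B+[-3T-1,3T+1]\subset(-\ell,\ell)$. The unitary group of $\cF$ carries the strong topology, in which it is a metrizable topological group.

\begin{Def}\label{DEFJ}
For $k\in\cS$ let $[k]$ be the closure of $\cW\,U_k(T)\,\cW(B)$ in the unitary group. The set of \textbf{imitable sources} is
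$$\cJ:=\{j\in\cS:[k+cj]\subset[k]\text{ for all }k\in\cS,\ c\in\R\}.$$
\end{Def}

The set $[k]$ is invariant under multiplication by $\cW$ from the left and by $\cW(B)$ from the right. Therefore $U_{k'}(T)\in[k]$ is equivalent to $[k']\subset[k]$. By its definition $\cJ$ is a linear space. It is closed in $\cS$ under uniform convergence, by (\ref{COMP}) with $f_n=0$.

\begin{Lem}\label{SPIKE}
Let $J$ be an interval and $h\in C_c^\infty(J)$. There are $h_n\in C_c^\infty(J)$ with $\|h_n\|_{L^q}\to0$ and $|\kappa h_n^d-h|_1\to0$.
\end{Lem}

\begin{proof}
Let $\varepsilon>0$. As $d$ is odd, $(h/\kappa)^{1/d}$ is a continuous real function with compact support in $J$. Approximating it uniformly, one finds $b\in C_c^\infty(J)$ with $|\kappa b^d-h|_1<\varepsilon$.

Choose $F_0\in C_c^\infty(0,1)$ with $\int F_0^d=1$. For $0<\delta<1$ let $F$ be the $1$-periodic function equal to $\delta^{-1/d}F_0(y/\delta)$ on $[0,1]$. The mean of $F^d$ is $1$, and the mean of $|F|^q$ is $\delta^{1-q/d}\int|F_0|^q$. Put $b_N(y):=b(y)F(Ny)$. As $N\to\infty$,
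$$\|b_N\|_{L^q}^q\to\delta^{1-q/d}\,\|F_0\|_{L^q}^q\,\|b\|_{L^q}^q\qquad\text{and}\qquad b_N^d\to b^d\ \text{ weakly in }L^2(J).$$
The kernel $C(x-y)$ is square integrable on $J\times J$ and hence defines a compact operator. Therefore $|b_N^d-b^d|_1\to0$. Take first $\delta$ small and then $N$ large. Then $\|b_N\|_{L^q}<\varepsilon$ and $|\kappa b_N^d-h|_1<\varepsilon$.
\end{proof}

Let $J$ be an interval with $J+[-T,T]\subset(-\ell,\ell)$, and choose a sign $\pm$. For $h\in C_c^\infty(J)$ and $p\in C^\infty([0,T])$ put $(h\otimes p)(t,x):=h(x\pm t)\,p(t)$. Consider the linear space of time profiles
$$\cT:=\{p\in C^\infty([0,T]):h\otimes p\in\cJ\text{ for all }h\in C_c^\infty(J)\}.$$

\begin{Lem}\label{RULE}
Let $p\in C^\infty([0,T])$ satisfy $\dot p,\ddot p\in\cT$. Suppose that $J\subset B$ or that $p$ vanishes near $0$. Then $p^d\in\cT$.
\end{Lem}

\begin{proof}
Let $k\in\cS$ and $h\in C_c^\infty(J)$. Take $h_n$ from (\ref{SPIKE}) and put $f_n:=h_n\otimes p$. Then $W_{f_n}(0)\in\cW(B)$ and
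$$\Box f_n=h_n\otimes\ddot p\pm2h_n'\otimes\dot p\in\cJ .$$
So $k_n:=k-\Box f_n$ satisfies $W_{f_n}(T)^*U_{k_n}(T)W_{f_n}(0)\in[k_n]\subset[k]$. Apply (\ref{COMP}) and (\ref{CRIT}) with $k+h\otimes p^d$ in place of $k$. They show that these operators converge, up to phases, to $U_{k+h\otimes p^d}(T)$. Thus $[k+h\otimes p^d]\subset[k]$. Since $k$ and $h$ are arbitrary, $p^d\in\cT$.
\end{proof}

\begin{Pro}\label{ALL}
$\cJ$ contains every smooth function with compact support in the open set $I^+(\{0\}\times B)\cap\{t<T\}$.
\end{Pro}

\begin{proof}
(a) Let $J$, a sign and $\chi\in C^\infty([0,T])$ be given, and consider two situations.
\begin{itemize}
\item[(i)] $J=B$ and $\chi=1$. Put $\cT_0:=\{0\}$.
\item[(ii)] There is a compact interval in $(0,T)$ such that $\chi=0$ before it, $\chi=1$ after it, and the space $\cT_0$ of smooth functions supported in it is contained in $\cT$.
\end{itemize}
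We claim that in both cases $\cJ$ contains every $j\in\cS$ with support in $\{x\pm t\in J,\ \chi(t)=1\}$.

First we show $\chi t^r\in\cT$ by induction on $r\ge0$. For $c\in\R$ put $p:=\chi\cdot(1+ct^r)$. Modulo $\cT_0$, both $\dot p$ and $\ddot p$ are $\chi$ times a polynomial of degree less than $r$, and they are zero if $r=0$. So they lie in $\cT$, and (\ref{RULE}) gives $p^d\in\cT$. Modulo $\cT_0$ one has $p^d=\chi\cdot(1+ct^r)^d$. This is a polynomial in $c$ with values in $\cT$. Its linear coefficient $d\,\chi t^r$ therefore lies in $\cT$.

By the Weierstrass theorem in the coordinates $(t,x\pm t)$, the function $j=\chi j$ is a uniform limit of finite sums of functions $h\otimes\chi t^r$ with $h\in C_c^\infty(J)$. The claim follows.

(b) Case (i) with the sign $-$ shows that $\cJ$ contains every $j\in\cS$ supported in the strip $S:=\{x-t\in B\}$.

(c) Let $0<t_1<T$ and $|x_1-y|<t_1$ with $y\in B$. The lightlike lines $x+t=x_1+t_1$ and $x-t=y$ meet at the time $t_0:=\frac12(x_1+t_1-y)\in(0,t_1)$. Take the sign $+$ and $J:=x_1+t_1+(-\varepsilon,\varepsilon)$. For small $\varepsilon$ one has $[t_0-\varepsilon,t_0+\varepsilon]\subset(0,t_1)$ and
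$$\{x+t\in J,\ |t-t_0|\le\varepsilon\}\subset S .$$
By (b) we are in case (ii), with the interval $[t_0-\varepsilon,t_0+\varepsilon]$. So $\cJ$ contains all smooth functions supported in some neighbourhood of $(t_1,x_1)$. A partition of unity completes the proof.
\end{proof}

\begin{The}\label{IMIT}
Let $t_0<s<t_1$. Let $u$ be a Weyl operator at time $s$ localized in $I^+(\{t_0\}\times B)$, and let $v$ be any Weyl operator at time $t_1$. Then there are $w_n\in\alpha_{t_0}(\cW(B))$ with
$$w_n^*\,v\,w_n\pto u^*\,v\,u .$$
The same holds for $t_0>s>t_1$, with $I^-$ in place of $I^+$.
\end{The}

\begin{proof}
After a time translation $t_0=0$ and $t_1=T$. Write $u=\alpha_s(W(a,b))$ and $v=\alpha_T(v_0)$ with $v_0\in\cW$.

(a) We show $e^{-iTH}u\in[0]$. Put $F(t,x):=a(x)+(t-s)b(x)$. Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ near $0$, and put $\zeta_n(t):=\zeta(n(t-s))$ and $f_n:=\zeta_nF$. Define
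$$k_n:=\zeta_n\Box F-\Box f_n\quad\text{for }t\le s,\qquad k_n:=0\quad\text{for }t\ge s .$$
The function $k_n$ vanishes near $t=s$, so it is smooth. For large $n$ it belongs to $\cJ$ by (\ref{ALL}), whence $U_{k_n}(T)\in[0]$.

On $[0,s]$ the functions $f_n$ and $k_n+\Box f_n$ are uniformly bounded and vanish for $t\le s-1/n$. So $\delta_n\to0$ in (\ref{COMP}) with $k=0$, and $W(a,b)^*U_{k_n}(s)\pto e^{-isH}$. Therefore
$$U_{k_n}(T)=e^{-i(T-s)H}U_{k_n}(s)\pto e^{-i(T-s)H}W(a,b)e^{-isH}=e^{-iTH}u .$$

(b) By (a) there are $w_n'\in\cW$ and $w_n\in\cW(B)$ with $Y_n:=w_n'e^{-iTH}w_n\to e^{-iTH}u$. Hence $Y_n^*v_0Y_n\to u^*vu$. The operators $w_n'$ and $v_0$ commute up to a phase. So $Y_n^*v_0Y_n$ equals $w_n^*vw_n$ up to a phase.

(c) The antiunitary time reversal fixes $\varphi$, reverses $\pi$ and commutes with $H$. It maps $\alpha_t(W(a,b))$ to $\alpha_{-t}(W(a,-b))$. This gives the last assertion.
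\end{proof}

\section{The algebra of the causal completion}\label{COMPL}

The model is interacting, except in (\ref{FREE}). Let $t_1<t_2$, let $B_1,B_2$ be intervals, and put
$$D:=I^+(\{t_1\}\times B_1)\cap I^-(\{t_2\}\times B_2),\qquad\cM:=\alpha_{t_1}(\cR(B_1))\vee\alpha_{t_2}(\cR(B_2)).$$

\begin{Lem}\label{COMM}
Let $u$ and $v$ be Weyl operators at times $s<s'$, both localized in $D$. Then $u^*v^*uv\in\cM$.
\end{Lem}

\begin{proof}
By (\ref{IMIT}) there are $w_n\in\alpha_{t_1}(\cW(B_1))$ with $w_n^*v^*w_n\pto u^*v^*u$. Fix $n$ and apply the time reversed form of (\ref{IMIT}) to the times $t_2>s'>t_1$. It shows that $v^*w_nv$ is, up to phases, a limit of operators $y^*w_ny$ with $y\in\alpha_{t_2}(\cW(B_2))$. So $v^*w_nv\in\cM$. Hence $\cM$ contains $w_n^*v^*w_nv$, and $w_n^*v^*w_nv\pto u^*v^*uv$.
\end{proof}

For a free field these commutators are scalars. With interaction they generate everything.

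\begin{Pro}\label{TWO}
$\cA_\cF(D)\subset\cM$.
\end{Pro}

\begin{proof}
Let $\{s\}\times J$ be a nonempty time slice of $D$, and let $h\in C_c^\infty(J)$. We use the following fact twice. If selfadjoint operators converge strongly on a common core to a selfadjoint operator, then their unitary groups converge strongly \cite[Theorems VIII.21, VIII.25]{RS}. The core is $\cD$.

(a) \emph{The field.} For small $\tau>0$ put $a:=\tau^{-1/d}h$, $u:=\alpha_s(W(a,0))$ and $v:=\alpha_{s+\tau}(W(a,0))$. Write $H^{(a)}:=W(a,0)^*HW(a,0)$. Since $W(a,0)^2=W(2a,0)$,
$$\alpha_{-s}(u^*v^*uv)=e^{i\tau H^{(a)}}\,e^{-i\tau H^{(2a)}}\,e^{i\tau H^{(a)}}\,e^{-i\tau H}.$$
Apart from the constant, the only term of (\ref{SHIFT}) of degree $d$ in $a$ is $\kappa\varphi(a^d)$, and all other terms have lower degree. So for $\tau\to0$ and $c=1,2$
$$\tau\big(H^{(ca)}-\text{const}\big)\psi\to\kappa c^d\varphi(h^d)\psi\qquad(\psi\in\cD).$$
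It follows that
$$\alpha_{-s}(u^*v^*uv)\pto\exp\big(i\kappa(2-2^d)\varphi(h^d)\big).$$
By (\ref{COMM}), $\alpha_s$ maps this limit into $\cM$. As $d\ge3$ is odd, the functions $\kappa(2-2^d)h^d$ are dense in real $L^2(J)$. Hence $\alpha_s(e^{i\varphi(b)})\in\cM$ for all $b\in C_c^\infty(J)$.

(b) \emph{The momentum.} Put $b:=h/\tau$ with $\tau$ small. By (a), applied at the times $s$ and $s+\tau$, the operator
$$W(0,b)^*\,\alpha_\tau(W(0,b))=\exp i\big(\tau H+\pi(h)+\text{const}\big)\,e^{-i\tau H}$$
is mapped into $\cM$ by $\alpha_s$. For $\tau\to0$ it converges, up to phases, to $e^{i\pi(h)}$.

Thus $\alpha_s(\cW(J))\subset\cM$ for every time slice of $D$.
\end{proof}

The passage to arbitrary open sets is purely geometric.

\begin{Lem}\label{GEO}
Let $E\subset\R^2$ be open and suppose:
\begin{itemize}
\item[\emph{(i)}] $I^+(E)\cap I^-(E)\subset E$;
\item[\emph{(ii)}] if $\{s\}\times B\subset E$, then $E$ contains the double cone over $\{s\}\times B$.
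\end{itemize}
Then $\Int G^{\perp\perp}\subset E$ for every tame $G\subset E$.
\end{Lem}

\begin{proof}
One may assume $G\subset\{|t|<T\}$. Let $z=(t,x)\notin E$. For $\varepsilon\ne0$ the compact segment $\{t+\varepsilon\}\times[x-|\varepsilon|,x+|\varepsilon|]$ is not contained in $E$. Otherwise $E$ would contain a slightly longer open segment, and (ii) would give $z\in E$.

Repeat this step in both time directions and let $\varepsilon\to0$. The complement of $E$ is closed. So the Arzel\`a--Ascoli theorem yields a $1$-Lipschitz function $\xi:\R\to\R$ whose graph $\gamma=\{(t',\xi(t')):t'\in\R\}$ contains $z$ and avoids $E$.

By (i) the relatively open sets $\gamma\cap I^+(G)$ and $\gamma\cap I^-(G)$ are disjoint. Neither is all of $\gamma$, since $G$ is bounded in time. As $\gamma$ is connected, it contains a point $z'$ outside both, that is, $z'\in G^\perp$. The point $z$ lies in the closure of $I^+(z')\cup I^-(z')$, and this union does not meet $G^{\perp\perp}$. Hence $z\notin\Int G^{\perp\perp}$.
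\end{proof}

We can now prove the main result.

\begin{The}\label{MAIN}
Let $P$ be bounded from below with $\deg P\ge4$, and let $\rho$ be any locally normal representation. Then
$$\cA(G^{\perp\perp})=\cA(G)$$
for every tame open set $G$, in particular for every bounded open set.
\end{The}

\begin{proof}
Let $E$ be the union of all open sets whose algebra is contained in $\cA(G)$. Then $G\subset E$, and $\cA(E)=\cA(G)$ by (\ref{ADD}). Property (ii) of (\ref{GEO}) follows from (\ref{DIAM}) and local normality.

To check (i), let $z\in I^+(z_1)\cap I^-(z_2)$ with $z_1,z_2\in E$. Choose segments $\{t_i\}\times B_i\subset E$ through $z_i$. Then $D$ is an open neighbourhood of $z$. By (\ref{TWO}) and local normality, $\cA(D)\subset\rho(\cM)\subset\cA(E)$. So $z\in E$.

Now (\ref{GEO}) gives $G\subset\Int G^{\perp\perp}\subset E$, which proves the theorem.
\end{proof}

Let $\mathcal{C}_0\subset\mathcal{C}$ be the set of causal completions of tame open sets. It is closed under finite joins.

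\begin{Cor}\label{JOIN}
One has $\cA(\bigvee_iM_i)=\bigvee_i\cA(M_i)$ for every finite family in $\mathcal{C}_0$, and for every family in $\mathcal{C}_0$ contained in a bounded set.
\end{Cor}

\begin{proof}
Write $M_i=G_i^{\perp\perp}$ with $G_i$ tame. Then $G:=\bigcup_iG_i$ is tame and $\bigvee_iM_i=G^{\perp\perp}$. Apply (\ref{MAIN}) to $G$ and to each $G_i$, and use (\ref{ADD}).
\end{proof}

Localization regions of single observables were studied by Kuckert \cite{K00} for general nets in at least three dimensions. In the present models one region decides exactly which local algebras commute with a given observable.

\begin{Cor}\label{LOC}
Let $X\in\cA(O)$ for some double cone $O$. There is a compact set $K_X\in\mathcal{C}$ such that, for every open $V$,
$$X\in\cA(V)'\quad\Longleftrightarrow\quad K_X\subset V^\perp .$$
It is the smallest of the sets $V^\perp$ with $V$ open and $X\in\cA(V)'$.
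\end{Cor}

\begin{proof}
By (\ref{ADD}) there is a largest open set $G$ with $X\in\cA(G)'$. Put $K_X:=G^\perp$. The implication from left to right and the minimality are clear.

Put $G_T:=G\cap\{|t|<T\}$. Since $G\supset\Int O^\perp$, the closed sets $G_T^\perp$ are compact for large $T$. They decrease to $K_X$. Now let $K_X\subset V^\perp$, and let $N\subset V$ be a compact disc. The set of points spacelike to all of $N$ is open and contains $K_X$. Hence it contains $G_T^\perp$ for some $T$. So $N\subset G_T^{\perp\perp}$, and (\ref{MAIN}) gives $\cA(N)\subset\cA(G)$. By (\ref{ADD}), $X\in\cA(V)'$.
\end{proof}

Interaction is necessary for (\ref{MAIN}). For the free field this goes back to Araki's example quoted in the introduction. We include a short proof which covers all remaining $P$.

\begin{Pro}\label{FREE}
Let $\deg P\le2$, and let $O_i$ be the double cone over $\{5i\}\times(-1,1)$ for $i=0,1,2$. Then $O_1\subset(O_0\cup O_2)^{\perp\perp}$, but $\cA(O_1)\not\subset\cA(O_0\cup O_2)$.
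\end{Pro}

\begin{proof}
The first claim holds since $O_1\subset I^+(O_0)\cap I^-(O_2)$. As $\rho$ is locally faithful, it suffices to prove the second one in the Fock representation.

Let $f$ solve $(\Box+m^2+P'')f=0$ with data in $C_c^\infty$. By (\ref{COMP}) with $\delta_n=0$, $\alpha_t(W_f(t))$ equals $W_f(0)$ up to a phase. The Weyl operators extend continuously to the real Sobolev space of data $K:=H^{1/2}\oplus H^{-1/2}$. So $\cA_\cF(O_i)$ is generated by the Weyl operators of a closed subspace $K_i\subset K$. It is the closure of the time zero data of the solutions with data in $C_c^\infty(-1,1)$ at time $5i$.

Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $(-1,1)$. Let $Q_i$ be the bounded operator on $K$ which evolves to time $5i$, multiplies by $\chi$ and evolves back. It is the identity on $K_i$. For $i\ne j$ the product $Q_iQ_j$ is compact, because the fundamental solution is smooth inside the light cone. For $y_0\in K_0$ and $y_2\in K_2$ one has
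$$y_0=Q_0(y_0+y_2)-Q_0Q_2y_2,\qquad y_2=Q_2(y_0+y_2)-Q_2Q_0y_0 .$$
So the sum map $K_0\oplus K_2\to K$ is bounded from below up to a compact term, and its range $K_0+K_2$ is closed. By the open mapping theorem $Q_1$ is compact on $K_0+K_2$. Since $\dim K_1=\infty$, it follows that $K_1\not\subset K_0+K_2$.

The symplectic form identifies $K$ with its dual. Hence some $y\in K$ is symplectically orthogonal to $K_0+K_2$ but not to $K_1$. Its Weyl operator commutes with $\cA_\cF(O_0\cup O_2)$ but not with $\cA_\cF(O_1)$.
\end{proof}

\section{Complements and meets}\label{MEET}

In this section the model is interacting and $\rho$ is irreducible. Use the lightlike coordinates $(x-t,x+t)$. Write $z\le z'$, respectively $z<z'$, if this inequality holds for both coordinates. Distinct points are achronally separated exactly if they are comparable under $\le$. The double cones are the bounded boxes $\{z:c<z<c'\}$.

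\begin{Def}\label{SIMPLE}
Let $c_1<\dots<c_{2n}$ be points, where $n\ge0$. Put $c_0:=(-\infty,-\infty)$, $c_{2n+1}:=(\infty,\infty)$ and $Z_i:=\{z:c_i<z<c_{i+1}\}$. The union of the $Z_i$ with odd $i$ and the union of the $Z_i$ with even $i$ are called \textbf{simple regions} with \textbf{corners} $c_1,\dots,c_{2n}$. If $M$ is one of the two, $M'$ denotes the other. Two simple regions are in \textbf{general position} if no lightlike line contains a corner of each.
\end{Def}

Thus a simple region is a finite union of double cones with spacelike separated closures, or the open causal complement of such a union.

\begin{Lem}\label{BOX}
A simple region $M$ is tame, and $M^\perp=\overline{M'}$. If $M$ and $N$ are in general position, then $M\cap N$ is simple and $\overline{M\cap N}=\overline M\cap\overline N$.
\end{Lem}

\begin{proof}
Let $Z$ be open and connected, and let $z\in Z^\perp$. The points of $Z$ below $z$ and those above $z$ form two disjoint, relatively closed sets which cover $Z$. So $Z^\perp$ consists of the upper and the lower bounds of $Z$. This gives $M^\perp=\overline{M'}$. It also gives tameness, because cutting a box $Z_i$ with a wide time slab does not change its bounds.

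In general position the finite endpoints of the coordinate intervals of $M$ differ from those of $N$. So a closed box of $M$ and a closed box of $N$ are either disjoint or intersect in the closure of the intersection of their interiors. Two different intersections of this kind lie in different boxes of $M$ or in different boxes of $N$. Hence they are strictly ordered by $<$. Unbounded intersections occur only if both regions are unbounded, and then one occurs at each end. So $M\cap N$ is simple.
\end{proof}

The next proof follows Driessler's idea \cite{D79} of deriving duality from the local Fock property.

\begin{Pro}\label{DUAL}
$\cA(M')=\cA(M)'$ for every simple region $M$.
\end{Pro}

\begin{proof}
By taking commutants one may assume that $M=O_1\cup\dots\cup O_n$ is bounded. The inclusion $\subset$ is locality.

(a) Dilate each $O_i$ slightly about its centre to $\hat O_i$, and a little more to $\tilde O_i$, so that the $\tilde O_i$ still have spacelike separated closures. Each triple is the Poincar\'e image of the double cones over three concentric time zero intervals. So by (K4) and (K5) there are type I factors $\cN_i$ with
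\begin{equation}\label{SPLIT}
\cA(O_i)\subset\cN_i\subset\cA(\hat O_i),\qquad\text{and}\qquad\cA(O_i)'\cap\cA(\tilde O_i)\subset\cA(M').
\end{equation}
The $\cN_i$ commute. So $\cN:=\bigvee_i\cN_i$ is a type I factor, namely their tensor product.

(b) Put $\hat M:=\bigcup_i\hat O_i$ and
$$\mathcal{B}:=\cA(\hat M')\vee\bigvee_i\big(\cN_i'\cap\cA(\tilde O_i)\big).$$
By locality and (\ref{SPLIT}), $\mathcal{B}\subset\cN'\cap\cA(M')$. A type I subfactor and its relative commutant generate the ambient algebra. So $\cN\vee\mathcal{B}$ contains the algebra of $\hat M'\cup\bigcup_i\tilde O_i$. This set is tame and has empty causal complement. By (\ref{MAIN}) and irreducibility its algebra is $B(\mathcal{H})$. Since $\cN$ is a type I factor and $\mathcal{B}\subset\cN'$, it follows that $\cN'=\mathcal{B}\subset\cA(M')$.

(c) The commutation theorem for tensor products gives
$$\cA(M)'=\cN'\vee\bigvee_i\big(\cA(O_i)'\cap\cN_i\big).$$
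By (b) and (\ref{SPLIT}) this algebra is contained in $\cA(M')$.
\end{proof}

\begin{The}\label{HAAG}
Let $\deg P\ge4$, and let $\rho$ be locally normal and irreducible. For all simple regions $M,N$
$$\cA(M\vee N)=\cA(M)\vee\cA(N),\qquad\cA(M^\perp)=\cA(M)',$$
and $\cA(M)\subset\cA(N)$ holds if and only if $M\subset N$. If $M$ and $N$ are in general position, then also
$$\cA(M\cap N)=\cA(M)\cap\cA(N).$$
\end{The}

\begin{proof}
The join law is (\ref{MAIN}) for the tame set $M\cup N$. The complement law is (\ref{DUAL}), since $\Int M^\perp=M'$.

Let $M,N$ be in general position and put $L:=M\cap N$. By (\ref{BOX}) the tame sets $M'\cup N'$ and $L'$ have the same causal complement $\overline L$. By (\ref{MAIN}) they have the same algebra. So (\ref{DUAL}) gives
$$\cA(M)\cap\cA(N)=\cA(M'\cup N')'=\cA(L')'=\cA(L).$$

Finally let $M\not\subset N$. As $N=\Int\overline N$, there is a double cone $O\subset M\setminus\overline N$ in general position with $N$. Then $\cA(O)\cap\cA(N)=\C1\ne\cA(O)$. Hence $\cA(M)\not\subset\cA(N)$.
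\end{proof}

\section{Observables on lightlike segments}\label{LIGHT}

It remains to show that general position cannot be omitted in (\ref{HAAG}).

\begin{Pro}\label{NULL}
Let $\sigma$ be a compact lightlike segment which is not a point. Then there is a non-scalar operator which belongs to $\cA(G)$ for every open $G\supset\sigma$.
\end{Pro}

\begin{proof}
It suffices to treat the Fock representation and bounded $G$. After a time translation $\sigma\subset\{0<t<T\}$. Let $\sigma=\{x+t=c,\ x-t\in\overline J\}$. The other lightlike direction is treated in the same way.

(a) If $k\in\cS$ and $\supp k\subset G$, then $e^{iTH}U_k(T)\in\cA_\cF(G)$. To see this, let $\psi(\cdot)$ be as in (\ref{PROP}). The vectors $H\psi(t)$ and $\varphi(k(t'))\psi(t)$ range over compact sets. Hence
$$e^{-i\tau\varphi(k(t+\tau))}e^{-i\tau H}\psi(t)=\psi(t+\tau)+o(\tau)$$
uniformly in $t$. Take $\tau=T/N$ and add up the $N$ errors. It follows that $e^{iTH}U_k(T)$ is the strong limit of the time ordered products of the operators $\alpha_{n\tau}(e^{-i\tau\varphi(k(n\tau))})$, $1\le n\le N$. These are localized in $G$.

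(b) Recall $\langle\Omega,W(a,b)\Omega\rangle=\exp\big(-\frac14\|\mu^{1/2}a\|^2-\frac14\|\mu^{-1/2}b\|^2\big)$. Fix $0\ne h\in C_c^\infty(J)$. Let $h_\nu$ be the positive multiple of $h(y)\cos\nu y$ for which
$$W_\nu:=W\big(h_\nu(\cdot-T),-h_\nu'(\cdot-T)\big)\qquad\text{satisfies}\qquad\langle\Omega,W_\nu\Omega\rangle=\tfrac12 .$$
Then $\sup|h_\nu|\to0$ for $\nu\to\infty$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$f_{\nu,n}(t,x):=h_\nu(x-t)\,\vartheta\big(n(x+t-c)\big),\qquad k_{\nu,n}:=-\Box f_{\nu,n}.$$
The support of $k_{\nu,n}$ lies within distance $1/n$ of $\sigma$. There is $n_0$, independent of $\nu$, such that for $n\ge n_0$ the function $f_{\nu,n}$ vanishes near $t=0$ and equals $h_\nu(x-t)$ near $t=T$.

(c) For any sequence $n(\nu)\ge n_0$ the functions $f_{\nu,n(\nu)}$ tend to $0$ uniformly. So (\ref{COMP}) gives $W_\nu^*U_{k_{\nu,n(\nu)}}(T)\pto e^{-iTH}$. Consequently there is one $\nu$ such that, for all $n\ge n_0$ and suitable phases $\theta_n$,
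$$\|Y_n\Omega-\theta_nW_\nu\Omega\|\le\tfrac12,\qquad\text{where }Y_n:=U_{k_{\nu,n}}(T)\,e^{iTH}.$$
Pass to a subsequence with $\theta_n\to\theta$ and $Y_n\to Y$ weakly. Then $\|Y\Omega-\theta W_\nu\Omega\|\le\frac12$. The distance of $W_\nu\Omega$ from $\C\Omega$ is $\sqrt3/2$, so $Y$ is not a scalar. By (a), $e^{iTH}Ye^{-iTH}$ lies in $\cA_\cF(G)$ for every open $G\supset\sigma$.
\end{proof}

\begin{Cor}\label{EDGE}
Let $P$ and $\rho$ be as in \emph{(\ref{HAAG})}. Let $O_1,O_2$ be disjoint double cones whose closures share a lightlike segment $\sigma$. Then $\cA(O_1)\cap\cA(O_2)\ne\C1=\cA(O_1\cap O_2)$.
\end{Cor}

\begin{proof}
Each compact subset of $O_i'$ is spacelike to a neighbourhood of $\sigma$. So the operator of (\ref{NULL}) commutes with $\cA(O_i')$. By (\ref{DUAL}) it lies in $\cA(O_i)$.
\end{proof}

\section{Final comments and outlook}

By (\ref{MAIN}) and (\ref{FREE}), a $P(\varphi)_2$ model is interacting if and only if the algebra of a bounded open set depends only on the element of the causal logic which the set generates. The criterion uses neither particles nor scattering states. It also shows that the classical counterexample to Haag's join law reflects the linearity of the free field, and not a conflict with locality, covariance or positivity of the energy.

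The postulate does not hold in these models without qualification. To avoid single points, Casini \cite[sec.\,III]{C02} suggested the lattice of open sets with the complement $G\mapsto\Int G^\perp$. By (\ref{EDGE}) the net is not a homomorphism on that lattice. The join law fails there too: for two double cones with a common edge $\sigma$, the set $G=O_1'\cup O_2'$ has $G^\perp=\sigma$, whose interior is empty, and yet $\cA(G)\ne B(\mathcal{H})$. So lightlike segments must be kept in the causal complement. This is a field theoretic counterpart of the view taken in \cite{C24,CDM25} that localization has to include achronal regions which are not spacelike.

The results are confined to two spacetime dimensions. The proof of (\ref{COMP}) uses the local Fock property and the bound (\ref{YOUNG}), and neither is available for the $\varphi^4_3$ model. The arguments for (\ref{COMM}) and (\ref{GEO}), on the other hand, do not depend on the dimension. Whether interaction implies the join law in three or four dimensions is left open.

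\end{document}
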